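\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{esint}
\usepackage{dsfont}
\usepackage{enumitem}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\Div}{div}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\1}{\mathds{1}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Skew}{\mathrm{Skew}}
\newcommand{\GSBD}{\mathrm{GSBD}}
\newcommand{\GSBV}{\mathrm{GSBV}}
\newcommand{\SBV}{\mathrm{SBV}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\eps}{\varepsilon}

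\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}

\title[The bending limit of thin brittle rods and plates]{The bending limit of thin brittle rods and plates in linearized and nonlinear elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive bending theories for brittle rods and plates, in every dimension and codimension, as $\Gamma$-limits of the Griffith energy. We also prove compactness up to piecewise rigid motions, with the optimal bound on the limiting cracks and folds. Both results hold for linearized and for frame-indifferent elastic energies, without bounds on the deformations or regularization of the cracks.

The nonlinear case rests on a geometric rigidity estimate for $\GSBV^p$ functions with a small jump set, which we prove in every dimension.
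\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We study brittle elastic bodies that are thin in some directions. Let $n\ge2$, $1\le m\le n-1$ and $k:=n-m$. Fix bounded, connected, open Lipschitz sets $S\subset\R^m$ and $\Sigma\subset\R^k$, where $\Sigma$ has measure one and barycenter zero. The reference configuration is
\[
\Omega_h:=S\times h\Sigma\subset\R^n,\qquad h\searrow0.
\]
For $n=3$ it is a rod if $m=1$ and a plate if $m=2$. We treat two material models side by side.

\begin{enumerate}
\item[(L)] \emph{Linearized elasticity.} Here $W(F)=\frac12F:\C F$, where $\C$ has the major and minor symmetries and is positive definite on symmetric matrices. We set $\calG:=\Skew(n)$, $X(U):=\GSBD^2(U)$ and $\calQ(F):=F:\C F$.
\item[(N)] \emph{Nonlinear elasticity.} Here $W:\R^{n\times n}\to[0,\infty]$ is a Borel function of class $C^2$ near $SO(n)$, with $W(\Id)=0$, $W(RF)=W(F)$ for $R\in SO(n)$, and $W\ge c\dist^2(\cdot,SO(n))$ for some $c>0$. We set $\calG:=SO(n)$, $X(U):=\GSBV^2(U;\R^n)$ and $\calQ(F):=D^2W(\Id)[F,F]$.
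\end{enumerate}
In both cases $W\ge c\,d^2$, where $d(F):=\dist(F,\calG)$. No upper bound is imposed in (N), so $W$ may be infinite where $\det F\le0$. For $\beta>0$ and $w\in X(\Omega_h)$ the Griffith energy is
\begin{equation}\label{eq: Fh}
F_h(w):=\frac1{h^{k+2}}\int_{\Omega_h}W(\nabla w)\,dx+\frac{\beta}{h^k}\Hm^{n-1}(J_w).
\end{equation}
With these weights, bending the body and cutting it through both cost energy of order one.

Write $x=(x',x'')\in\R^m\times\R^k$, $\tilde x:=(0,x'')$ and $T_hx:=(x',hx'')$. To $w_h$ on $\Omega_h$ we always associate $y_h:=w_h\circ T_h$ and $\nabla_hy_h:=(\nabla w_h)\circ T_h$ on $\Omega_1$. We put $E_h(y_h):=F_h(w_h)$ if $w_h\in X(\Omega_h)$, and $E_h(y_h):=\infty$ otherwise.

A limit configuration has three parts: a map $y:S\to\R^n$, a frame $R:S\to\calG$ with $\partial_iy=Re_i$ for $i\le m$, and a partition $\calP$ of $S$ into pieces that drift infinitely far apart. Its curvature is $K=(K_1,\dots,K_m)$, where $K_i:=\partial_iR$ in case (L) and $K_i:=R^T\partial_iR$ in case (N). On the admissible set $\calA$ defined in Section \ref{sec: main}, the limit energy is
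\begin{equation}\label{eq: E0}
E_0(y,R,\calP):=\frac12\int_S\calQ_\Sigma(K)\,dx'+\beta\,\Hm^{m-1}(J_y\cup J_R\cup\partial^*\calP),
\end{equation}
and $E_0:=\infty$ elsewhere. Here
\begin{equation}\label{eq: QSigma}
\calQ_\Sigma(K):=\inf_{\alpha\in H^1(\Sigma;\R^n)}\int_\Sigma\calQ(K\tilde x\,|\,\nabla''\alpha)\,dx'',\qquad K\tilde x:=(K_1\tilde x|\cdots|K_m\tilde x).
\end{equation}
The bulk term is the energy of the ansatz $y+hR\tilde x+O(h^2)$ after optimizing the warping of the cross-section. The surface term charges cracks and folds alike.

Ginster and Gladbach \cite{GG} proved $\Gamma$-convergence and a sharp compactness theorem in case (L) for $n=2$, and they asked about compactness in higher dimensions. We prove both results for all $n$ and $m$, and in both cases (L) and (N). For $n=3$, case (N) gives a Kirchhoff theory of brittle plates and a bending--torsion theory of brittle rods, starting from the nonlinear Griffith energy with no further hypothesis. To our knowledge, such a derivation was available only for planar beams, and there only under uniform bounds on $w$ and $\nabla w$ \cite{Sc17}.

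The missing tool has been a geometric rigidity estimate for discontinuous deformations in dimension three. We prove one in Theorem \ref{thm: rigidity}. After removing a set whose perimeter is controlled by the area of the crack, the estimate of Friesecke, James and M\"uller holds without loss.

The next section places these results in the literature.

\section{Elasticity, thin structures, and fracture}

\subsection{Rigidity}
Let $U\subset\R^n$ be a bounded connected Lipschitz domain and $1<p<\infty$. For $v\in W^{1,p}(U;\R^n)$ one has
\begin{equation}\label{eq: FJM}
\min_{R\in SO(n)}\|\nabla v-R\|_{L^p(U)}\le C(U,p)\,\|\dist(\nabla v,SO(n))\|_{L^p(U)}.
\end{equation}
This is proved in \cite{FJM} for $p=2$; see \cite{CS} for general $p$. Its linear counterpart is Korn's inequality. Cagnetti, Chambolle and Scardia \cite{CCS}, building on \cite{CCF,CCI}, extended Korn's inequality to functions with a small jump set in every dimension. Harutyunyan \cite{Ha} recently gave a version for thin shells.

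Less is known in the nonlinear setting. Chambolle, Giacomini and Ponsiglione \cite{CGP} showed that cracked bodies with no elastic energy are piecewise rigid. Friedrich and Schmidt \cite{FS} proved a quantitative version in the plane. The estimates we know of in higher dimensions require a second gradient \cite{Fr20} or a curvature term on the free surface \cite{FKZ21} in the energy.

\subsection{Thin elastic structures}
Without fracture, the bulk term in \eqref{eq: E0} was derived in \cite{FJM} for plates and by Mora and M\"uller \cite{MM} for rods. Both proofs apply \eqref{eq: FJM} on cells of size $h$ and compare neighboring cells. We do the same, and we organize the outcome as a decomposition in the spirit of Griso \cite{Gr}.

\subsection{Thin brittle structures}
The variational form of Griffith's theory is due to Francfort and Marigo \cite{FM}. Linearized brittle plates were derived by Babadjian and Henao \cite{BH} and by Almi and Tasso \cite{AT}. Results on linearized shells are announced in \cite{Ha}, and a linearized theory of three-dimensional rods is announced in \cite{GG}.

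For nonlinear energies in the bending regime, Schmidt \cite{Sc17} treated planar beams and expected a plate theory to follow once the rigidity estimate of \cite{FS} was extended to three dimensions. The three-dimensional results obtained since then concern voids or soft inclusions. Santilli and Schmidt \cite{SS} restrict the geometry of the inclusions. Friedrich, Kreutz and Zemas \cite{FKZ24,FKZ25} add a Willmore-type regularization. In \cite{FKZ25} they name the restriction of \cite{FS} to the plane as the main obstruction to treating three-dimensional fracture.

\section{Notation}

The letter $C$ stands for constants that do not depend on $h$. We write $|E|$ for Lebesgue measure, $\partial^*E$ for the reduced boundary, $B_r:=B(0,r)$, and $M$ for the centered maximal operator. For a ball $B$, the concentric dilate is $\lambda B$. A matrix is split as $F=(F_\parallel|F_\perp)$ after its $m$-th column. Its Euclidean norm is $|F|$ and its operator norm is $\|F\|$. Gradients of discontinuous functions are approximate gradients. A Caccioppoli partition $\calP=(P_j)$ of $S$ is a countable partition with finite total perimeter, and $\partial^*\calP:=S\cap\bigcup_j\partial^*P_j$.

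A \emph{rigid motion} is an affine map $a$ with $\nabla a\in\calG$. A \emph{neutral motion} is a rigid motion in case (L) and a constant map in case (N). Adding a neutral motion does not change the energy. For affine $a$ we set $|a|:=|a(0)|+|\nabla a|$ and $\hat a(x'):=(a(x',0),\nabla a)$. We often use the elementary inequality
\begin{equation}\label{eq: affine}
\sup_{B(x,r)}|a|+r|\nabla a|\le C(\theta)\Big(\fint_E|a|^2\Big)^{1/2}\quad\text{if }E\subset B(x,r),\ |E|\ge\theta|B(x,r)|.
\end{equation}

\section{Main results}\label{sec: main}

Let $\calA_b$ be the set of bounded pairs $(y,R)\in\SBV^2(S;\R^n\times\R^{n\times n})$ with $R\in\calG$ and $\nabla y=R_\parallel$ almost everywhere. A triple $(y,R,\calP)$ belongs to $\calA$ if $\calP$ is a Caccioppoli partition of $S$ and
\[
(y,R)=(\tilde y,\tilde R)+\sum_l\1_{P^l}\,\hat c^{\,l}
\]
for some $(\tilde y,\tilde R)\in\calA_b$, some Caccioppoli partition $(P^l)$, and neutral motions $c^l$. In case (N), by Lemma \ref{lemma: Poincare}, this says exactly that $y\in\GSBV^2(S;\R^n)$, $R\in\SBV^2(S;SO(n))$ and $\nabla y=R_\parallel$.

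\begin{defi}\label{def: convergence}
Let $\calP=(P_j)$ be a countable partition of $S$ into sets of positive measure. We write $y_h\to(y,R,\calP)$ if there are neutral motions $a_h^j$ with $|a_h^i-a_h^j|\to\infty$ for $i\ne j$ such that, for every $j$,
\[
(y_h-a_h^j\circ T_h,\ \nabla_hy_h-\nabla a_h^j)\to(y,R)\quad\text{in measure on }P_j\times\Sigma.
\]
\end{defi}

Our first theorem concerns compactness.

\begin{thm}\label{thm: compactness}
Assume (L) or (N), and let $\sup_hE_h(y_h)<\infty$. Then along a subsequence $y_h\to(y,R,\calP)\in\calA$. Moreover, there are sets $\sigma_h\subset\Omega_1$ of finite perimeter such that the following hold, with $a_h^j$ as in Definition \ref{def: convergence}.
\begin{enumerate}[label=(\roman*)]
\item $\displaystyle\sum_j\int_{(P_j\times\Sigma)\setminus\sigma_h}|y_h-a_h^j\circ T_h-y|^2+|\nabla_hy_h-\nabla a_h^j-R|^2\,dx\to0$.
\item $|\sigma_h|\to0$ and $\displaystyle\sup_h\int_{\Omega_1\cap\partial^*\sigma_h}|(\nu',\tfrac1h\nu'')|\,d\Hm^{n-1}<\infty$, where $\nu$ is the normal.
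\item $\displaystyle\Hm^{m-1}(J_y\cup J_R\cup\partial^*\calP)\le\liminf_{h\to0}h^{-k}\Hm^{n-1}(J_{w_h})$.
\end{enumerate}
\end{thm}

\begin{rem}
In case (L) with $n=2$ this recovers the compactness theorem of \cite{GG}, with the perimeter of $\sigma_h$ measured inside $\Omega_1$. Here, in addition, the partition does not depend on $h$ and the gradients converge. By the next theorem the constant $1$ in (iii) is optimal.
\end{rem}

\begin{thm}\label{thm: Gamma}
Assume (L) or (N). Then $E_h$ $\Gamma$-converges to $E_0$ in the following sense.
\begin{enumerate}[label=(\roman*)]
\item If $y_h\to(y,R,\calP)$, then $E_0(y,R,\calP)\le\liminf_{h\to0}E_h(y_h)$.
\item For every $(y,R,\calP)\in\calA$ there are $y_h\to(y,R,\calP)$ with $E_h(y_h)\to E_0(y,R,\calP)$. One can take $a_h^j=(j-1)e_1/h$. In case (N) one can also arrange that $d(\nabla_hy_h)\to0$ uniformly.
\end{enumerate}
\end{thm}

\begin{rem}
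Let $n=3$ in case (N). For a plate, $R=(\nabla y\,|\,\mathbf n)$ with $\mathbf n=\partial_1y\wedge\partial_2y$, and
\[
E_0=\frac1{24}\int_S\calQ_2\big((\nabla y)^T\nabla\mathbf n\big)\,dx'+\beta\,\Hm^1(J_y\cup J_{\nabla y}\cup\partial^*\calP),
\]
where $\calQ_2$ is the reduced form of \cite{FJM}. For a rod, $\calQ_\Sigma$ is the bending--torsion form of \cite{MM}. In case (L) with $n=2$ and $\calP=\{S\}$, $E_0$ is the Euler--Bernoulli energy of \cite{GG}.
\end{rem}

\begin{rem}
For $k=1$ the frame $R$ is determined by $\nabla y$, and $E_h$ also $\Gamma$-converges to $E_0(y,R,\{S\})$ under plain convergence in measure. Indeed, let $y_h\to y$ in measure with bounded energy. Then the maps $a_h^j\circ T_h$ of Theorem \ref{thm: compactness} converge, and hence so do the $a_h^j$, because a skew-symmetric matrix is determined by $n-1$ of its columns. Thus $\calP=\{S\}$.
\end{rem}

Case (N) relies on the following estimate.

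\begin{thm}\label{thm: rigidity}
Let $n\ge2$ and $1<p<\infty$, and let $U\subset\R^n$ be a bounded connected Lipschitz domain. There is $C=C(U,p)$ such that for every $w\in\GSBV^p(U;\R^n)$ there are a set $\omega\subset U$ and a map $v\in W^{1,p}(U;\R^n)$ with $v=w$ on $U\setminus\omega$,
\[
\Hm^{n-1}(\partial^*\omega)+|\omega|^{\frac{n-1}n}\le C\,\Hm^{n-1}(J_w),
\]
and
\[
\|\dist(\nabla v,SO(n))\|_{L^p(U)}\le C\,\|\dist(\nabla w,SO(n))\|_{L^p(U)}.
\]
In particular, there are $R\in SO(n)$ and $b\in\R^n$ with
\[
\int_{U\setminus\omega}|\nabla w-R|^p+|w-Rx-b|^p\,dx\le C\int_U\dist^p(\nabla w,SO(n))\,dx.
\]
\end{thm}

\section{The spaces $\GSBV^p$, $\GSBD^2$ and geometric rigidity}\label{sec: rigidity}

A function $w$ lies in $\GSBV^p$ if all truncations of its components lie in $\SBV$, $\nabla w\in L^p$, and $\Hm^{n-1}(J_w)<\infty$. We refer to \cite{AFP} for these spaces and to \cite{DM} for $\GSBD^2$. Functions in $\GSBD^2$ have an approximate gradient almost everywhere, and its symmetric part is the strain $ew$ \cite{CCS}. We use the following result.

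\begin{prop}[{\cite[Theorem 1.2]{CCS}}]\label{prop: Korn}
Let $U\subset\R^n$, $n\ge2$, be a bounded Lipschitz domain. For every $w\in\GSBD^2(U)$ there are $\omega\subset U$ and $v\in H^1(U;\R^n)$ with $v=w$ on $U\setminus\omega$, $\Hm^{n-1}(\partial^*\omega)\le C(U)\Hm^{n-1}(J_w)$, and $\|ev\|_{L^2}\le C(U)\|ew\|_{L^2}$.
\end{prop}

Until the end of the proof of Theorem \ref{thm: rigidity} we take $\calG=SO(n)$. We first prove a weak estimate on balls by finding many segments whose length is almost preserved. The upper bound on their length comes from slicing the deformation, and the lower bound from slicing its inverse. This idea goes back to Kohn \cite{Ko}. Its combination with Lipschitz truncation and degree theory was developed for multiwell problems by Conti and Schweizer \cite{CS}, Chermisi and Conti \cite{ChC}, and Jerrard and Lorent \cite{JL}. We adapt it to cracks by covering them with balls which most segments miss, both in the domain and in the image.

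The covering is provided by Vitali's lemma. For a finite measure $\mu$ on $\R^n$ and $\delta>0$ there is a union $O$ of open balls $B(x_i,r_i)$ such that
\begin{equation}\label{eq: Vitali}
\sum_ir_i^{n-1}\le\frac{5^{n-1}}\delta\mu(\R^n),\qquad\mu(B(x,r))\le\delta r^{n-1}\quad\text{for all }x\notin O,\ r>0.
\end{equation}

\begin{lemma}\label{lemma: pairs}
Let $B$ be $B_1$ or $B_2$, let $g\in\BV(B;\R^n)$, and let $O$ be a union of balls whose radii satisfy $\sum_ir_i^{n-1}\le\gamma$. Suppose that
\[
\int_{B\setminus O}(\|\nabla g\|-1)^+\,dx+|D^sg|(B\setminus O)\le\eps.
\]
Then for $t>0$ the set of pairs $(x,z)\in B\times B$ with $|g(x)-g(z)|>|x-z|+t$ has measure at most $C(\gamma+\eps/t)$.
\end{lemma}

\begin{proof}
Fix a direction $\xi$. By \cite[Section 3.11]{AFP}, on almost every line $\ell$ parallel to $\xi$ the restriction $g_\ell$ has bounded variation, and for almost all $x,z\in\ell\cap B$
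\[
|g(x)-g(z)|\le|x-z|+e(\ell),\qquad e(\ell):=\int_{\ell\cap B}(\|\nabla g\|-1)^+\,d\Hm^1+|D^sg_\ell|(\ell\cap B).
\]
The integral of $e$ over the lines that miss $O$ is at most $\eps$. So the lines that meet $O$ or satisfy $e(\ell)>t$ have $(n-1)$-dimensional measure at most $C(\gamma+\eps/t)$. Now integrate in polar coordinates $z=x+s\xi$.
\end{proof}

\begin{prop}\label{prop: ball}
There are $\delta_0,C>0$, depending only on $n$, with the following property. If $B$ is a ball of radius $r$ and $w\in\GSBV^p(16B;\R^n)$ satisfies $\Hm^{n-1}(J_w)\le\delta_0r^{n-1}$, then there is a rigid motion $a$ such that
\[
|w-a|\le Cr\fint_{16B}d(\nabla w)\,dx
\]
on a subset of $B$ of measure at least $\frac9{10}|B|$.
\end{prop}

\begin{proof}
By scaling, $B=B_1$. Put $f:=\1_{B_{16}}d(\nabla w)$ and $\mu:=\Hm^{n-1}\llcorner J_w$. It suffices to obtain the bound $|w-a|\le C\eps$ for each $\eps>\|f\|_{L^1}$. The motions then stay bounded as $\eps\searrow\|f\|_{L^1}$, and any limit point has the required property. All constants in this proof depend only on $n$.

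\emph{Step 1: Lipschitz truncation.} For a ball $B'\subset B_{16}$ of radius $s$, let $c_{B'}$ be a vector of medians of the components of $w$ in $B'$. The functions $\min\{(w-c_{B'})_i^\pm,t\}$ lie in $\SBV(B')$ and vanish on half of $B'$. The Poincar\'e inequality in $\BV$ therefore gives
\[
t\,|\{x\in B':|(w-c_{B'})_i|\ge t\}|\le Cs\Big(\int_{B'}|\nabla w|\,dx+t\mu(B')\Big).
\]
Since $|\nabla w|\le\sqrt n+f$, there is $\delta_1>0$ such that $\mu(B')\le\delta_1s^{n-1}$ implies
\begin{equation}\label{eq: median}
|w-c_{B'}|\le Cs\Big(1+\fint_{B'}f\Big)\quad\text{in $B'$, outside a set of measure }2^{-n-3}|B'|.
\end{equation}
We take $\delta_0\le\delta_1$, and fix a small $\eps_0>0$ below. If $\eps\ge\eps_0$, then \eqref{eq: median} shows that $a(x)=x+c_{B_1}$ works. So let $\eps<\eps_0$.

Let $O=\bigcup_iB(x_i,r_i)$ be given by \eqref{eq: Vitali} for $\mu$ and $\delta_1$. Then $\sum_ir_i^{n-1}\le\gamma:=5^{n-1}\delta_0/\delta_1$. We may assume $\gamma\le1$, so that $|O|\le C\gamma$. Let $G$ be the set of points $x\in B_4\setminus O$ at which $w$ is approximately continuous and $Mf(x)\le1$. The weak maximal inequality gives $|B_4\setminus(G\cup O)|\le C\eps$.

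For $x\in G$ and $s\le8$, \eqref{eq: median} yields $|c_{B(x,s)}-c_{B(x,s/2)}|\le Cs$. Summing over dyadic scales gives $|w(x)-c_{B(x,s)}|\le Cs$. For $x,z\in G$ and $s=|x-z|$, \eqref{eq: median} also yields $|c_{B(x,s)}-c_{B(z,s)}|\le Cs$. Hence $w|_G$ is $L$-Lipschitz with $L=L(n)$. Let $v:\R^n\to\R^n$ be an $L$-Lipschitz extension. As $\nabla v=\nabla w$ almost everywhere on $G$,
\begin{equation}\label{eq: v energy}
\int_{B_4\setminus O}d(\nabla v)\,dx\le C\eps,\qquad\int_{B_4}d^2(\nabla v)\,dx\le C(\eps+\gamma).
\end{equation}
By \eqref{eq: FJM}, the Poincar\'e inequality and the Lipschitz bound, $v$ is uniformly close to a rigid motion. After composing $w$ and $v$ with its inverse we have
\begin{equation}\label{eq: close}
\sup_{B_4}|v-\id|\le\kappa,
\end{equation}
where $\kappa\in(0,1)$ is as small as we wish if $\eps_0$ and $\delta_0$ are small.

\emph{Step 2: an inverse of bounded variation.} Let $H$ be the set of points of $B_4\setminus O$ at which $v$ is differentiable and $d(\nabla v)\le\frac12$. Let $Z:=B_4\setminus(O\cup H)$. Then $|Z|\le C\eps$. On $H$ we have $\det\nabla v\ge2^{-n}$ and $\|(\nabla v)^{-1}\|\le1+2d(\nabla v)$. Write $N(z,E):=\#(E\cap v^{-1}(z))$. The area formula gives $\int N(z,E)\,dz\le L^n|E|$.

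By \eqref{eq: close}, the degree of $v$ on $B_4$ equals one at every point of $B_2$. So for almost every $z\in B_2$ we have $\sum_{x\in B_4\cap v^{-1}(z)}\sgn\det\nabla v(x)=1$, and consequently
\begin{equation}\label{eq: degree}
N(z,H)\le1+N(z,B_4\setminus H).
\end{equation}
Define $g\in L^1(B_2;\R^n)$ by
\[
g(z):=\sum_{x\in B_4\cap v^{-1}(z)}x\,\sgn\det\nabla v(x).
\]
For $\varphi\in C_c^\infty(B_2;\R^n)$, the function $\varphi\circ v$ vanishes near $\partial B_4$. The area formula and the Piola identity give
\[
\int_{B_2}g\,\Div\varphi\,dz=\int_{B_4}x\,(\Div\varphi)(v)\det\nabla v\,dx=-\int_{B_4}(\adj\nabla v)\,\varphi(v)\,dx.
\]
Thus $g\in\BV(B_2;\R^n)$, and $Dg$ is the push-forward under $v$ of the measure $\1_{B_4}\adj\nabla v\,dx$.

The set $O':=\bigcup_iB(v(x_i),Lr_i)$ contains $v(O)$. So only $Z$ and $H$ contribute to $Dg$ on $B_2\setminus O'$. The contribution of $Z$ has mass at most $C\eps$. The contribution of $H$ is absolutely continuous with density $\sum_{x\in H\cap v^{-1}(z)}(\nabla v(x))^{-1}$. By \eqref{eq: degree}, for $z\notin O'$ the operator norm of this density is at most
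\[
1+N(z,Z)+2\sum_{x\in H\cap v^{-1}(z)}d(\nabla v(x)).
\]
The area formula and \eqref{eq: v energy} now yield
\begin{equation}\label{eq: g energy}
\int_{B_2\setminus O'}(\|\nabla g\|-1)^+\,dz+|D^sg|(B_2\setminus O')\le C\eps.
\end{equation}

\emph{Step 3: most distances are almost preserved.} Let $E\subset B_2$ be the union of $B_2\cap v(B_4\setminus H)$ and the null set on which the degree formula fails. Put $Y:=(B_1\cap H)\setminus v^{-1}(E)$. If $x\in Y$, then all preimages of $v(x)$ in $B_4$ lie in $H$. Hence $x$ is the only one, and $g(v(x))=x$. By \eqref{eq: degree},
\[
2^{-n}|H\cap v^{-1}(E)|\le\int_EN(z,H)\,dz\le|E|+L^n|B_4\setminus H|\le C(\gamma+\eps).
\]
Therefore $|B_1\setminus Y|\le C(\gamma+\eps)$.

Apply Lemma \ref{lemma: pairs} to $v$ on $B_1$, using \eqref{eq: v energy}, and to $g$ on $B_2$, using \eqref{eq: g energy}. Since $\det\nabla v\ge2^{-n}$ on $Y$ and $v$ is injective there, pulling back the exceptional pairs of $g$ to $Y\times Y$ increases their measure by a factor of at most $4^n$. We conclude that
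\begin{equation}\label{eq: good pair}
\big||v(x)-v(z)|-|x-z|\big|\le t
\end{equation}
for all $(x,z)\in B_1\times B_1$ outside a set of measure $\tau:=C(\gamma+\eps+\eps/t)$. We take $t:=\Lambda\eps$. By choosing $\Lambda$ large, and then $\delta_0$ and $\eps_0$ small, we make $\tau$ as small as we wish and ensure $t\le1$.

\emph{Step 4: the rigid motion.} Choose points $p_0\in B(0,\frac1{16n})$ and $p_i\in B(\frac12e_i,\frac1{16n})$, $1\le i\le n$, independently and uniformly at random. With probability at least $1-C\sqrt\tau>0$, all pairs $(p_i,p_j)$ satisfy \eqref{eq: good pair}, and for each $i$ so does $(p_i,x)$ for all $x\in B_1$ outside a set of measure $\sqrt\tau$. Fix such points.

The matrix with columns $p_i-p_0$ has a bounded inverse. Define the linear map $T$ by $T(p_i-p_0)=v(p_i)-v(p_0)$. By \eqref{eq: close}, $|T-\Id|\le C\kappa$, so $\det T>0$ for small $\kappa$. Suppose that $(p_i,x)$ satisfies \eqref{eq: good pair} for $i=0,\dots,n$. Polarization gives
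\[
(v(x)-v(p_0))\cdot T(p_i-p_0)=(x-p_0)\cdot(p_i-p_0)+O(t),
\]
that is, $T^T(v(x)-v(p_0))=x-p_0+O(t)$. The choices $x=p_j$ show that $T^TT=\Id+O(t)$, and so $T=R+O(t)$ for some $R\in SO(n)$. Hence
\[
|v(x)-v(p_0)-R(x-p_0)|\le C\Lambda\eps
\]
outside a subset of $B_1$ of measure $(n+1)\sqrt\tau$. Since $v=w$ on $G$ and $|B_1\setminus G|\le C(\gamma+\eps)$, the claim follows.
\end{proof}

We pass to the full estimate by gluing rigid motions on a Whitney decomposition, as is done in the linear theory \cite{CCI,CCS}.

\begin{proof}[Proof of Theorem \ref{thm: rigidity}]
Put $f:=\1_Ud(\nabla w)$ and $\mu:=\Hm^{n-1}\llcorner J_w$. Let $O$ be given by \eqref{eq: Vitali} for a small $\delta=\delta(U)$ fixed below. Set $\omega:=O\cap U$ and $F:=\overline U\setminus O$. As $U$ is Lipschitz, $U\cap B(x_i,r_i)$ has perimeter at most $Cr_i^{n-1}$. This gives the bounds on $\omega$. If $F$ is empty we take $v=\id$, so assume it is not.

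Let $\Lambda$ be a large dimensional constant. We use the corkscrew and chain properties of Lipschitz domains. For $x\in\overline U$ and $0<r\le\Lambda\diam U$ there is a ball $B_{x,r}$ of radius at least $r/C$ with $16B_{x,r}\subset U\cap B(x,r)$. If $|x-\bar x|\le\Lambda r$ and $r/\Lambda\le\bar r\le\Lambda r$, then $B_{x,r}$ and $B_{\bar x,\bar r}$ are joined by a chain of at most $C$ balls $B$. These have radius at least $r/C$ and satisfy $16B\subset U\cap B(x,Cr)$, and consecutive balls overlap in at least half the volume of each.

If $x\in F$ and $\delta$ is small, then by \eqref{eq: Vitali} Proposition \ref{prop: ball} applies to every ball of such a chain. For $x\in F$, let $a_{x,r}$ be the rigid motion it provides on $B_{x,r}$. The good subsets of two consecutive balls share a fixed fraction of their volume. So \eqref{eq: affine} gives, for $x,\bar x\in F$ and $r,\bar r$ as above,
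\begin{equation}\label{eq: chain}
\sup_{B(x,\Lambda r)}|a_{x,r}-a_{\bar x,\bar r}|+r|\nabla a_{x,r}-\nabla a_{\bar x,\bar r}|\le Cr\fint_{B(x,Cr)}f\le Cr\inf_{B(x,\Lambda r)}Mf.
\end{equation}
Moreover, $a_{x,r}(x)\to w(x)$ as $r\to0$ whenever $x\in F\cap U$ is a point of approximate continuity of $w$ with $Mf(x)<\infty$.

Take a Whitney decomposition of $\R^n\setminus F$ into cubes $q$ of diameter $r_q$, with the usual partition of unity $\varphi_q$. We only need the cubes for which $\varphi_q$ does not vanish on $U$. Let $x_q\in F$ be a point nearest to $q$ and put $a_q:=a_{x_q,r_q}$. Define
\[
v:=w\ \text{ on }U\cap F,\qquad v:=\sum_q\varphi_qa_q\ \text{ on }U\setminus F.
\]
Since $v-a_q=\sum_{\bar q}\varphi_{\bar q}(a_{\bar q}-a_q)$, estimate \eqref{eq: chain} yields
\begin{equation}\label{eq: Whitney}
r_q^{-1}|v-a_q|+|\nabla v-\nabla a_q|\le CMf\quad\text{on }q\cap U.
\end{equation}
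Next, for almost every $z\in U$ we have
\begin{equation}\label{eq: telescope}
|v(z)-a_{x,r}(z)|\le CrMf(z)\quad\text{if }x\in F,\ |z-x|\le10r,\ r\le\diam U.
\end{equation}
For $z\in F$ this follows by summing \eqref{eq: chain} over the dyadic scales below $r$ with center $z$, and then changing the center to $x$. For $z\in q$ we start from \eqref{eq: Whitney}, sum over the scales between $r_q$ and $r$ with center $x_q$, and again change the center.

We claim that for all $z,\bar z\in U$ outside a null set
\begin{equation}\label{eq: Hajlasz}
|v(z)-v(\bar z)|\le C|z-\bar z|\,(1+Mf(z)+Mf(\bar z)).
\end{equation}
Let $r:=|z-\bar z|$. If $\dist(z,F)\le9r$, apply \eqref{eq: telescope} to both points, with $x\in F$ nearest to $z$. Otherwise let $z\in q$. There are boundedly many $\bar q$ with $\varphi_{\bar q}\ne0$ at $z$ or $\bar z$, and they have size comparable to $r_q$. For each of them $\varphi_{\bar q}(a_{\bar q}-a_q)$ has Lipschitz constant at most $CMf(z)$, by \eqref{eq: chain}. This proves \eqref{eq: Hajlasz}.

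Since $Mf\in L^p$, \eqref{eq: Hajlasz} implies $v\in W^{1,p}(U;\R^n)$ \cite{Haj}. We have $\nabla v=\nabla w$ almost everywhere on $U\cap F$. Together with \eqref{eq: Whitney} this gives $d(\nabla v)\le CMf$ almost everywhere in $U$, and the maximal inequality yields the bound on $d(\nabla v)$. The last assertion follows from \eqref{eq: FJM} and the Poincar\'e inequality.
\end{proof}

From now on we treat (L) and (N) together.

\begin{defi}\label{def: good}
Let $w\in X(\Omega_h)$ and $\delta>0$. For $z\in h\Z^m$ put $Q_z:=(z+(-h,h)^m)\times h\Sigma$. We call $z$ \emph{$\delta$-good} if $Q_z\subset\Omega_h$ and $\Hm^{n-1}(J_w\cap Q_z)\le\delta h^{n-1}$.
\end{defi}

Let $z$ be good and $\eps_z:=\int_{Q_z}d^2(\nabla w)\,dx$. We rescale $Q_z$ and apply Proposition \ref{prop: Korn} with Korn's inequality, or Theorem \ref{thm: rigidity} with \eqref{eq: FJM}. We obtain $\omega_z\subset Q_z$, a map $v_z\in H^1(Q_z;\R^n)$ equal to $w$ outside $\omega_z$, and a rigid motion $a_z$ with gradient $R_z$, such that
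\begin{equation}\label{eq: cell}
\begin{gathered}
\int_{Q_z}|\nabla v_z-R_z|^2+h^{-2}|v_z-a_z|^2\,dx\le C\eps_z,\\
\Hm^{n-1}(\partial^*\omega_z)+h^{-1}|\omega_z|\le C\Hm^{n-1}(J_w\cap Q_z).
\end{gathered}
\end{equation}
We always take $\delta$ so small that $|\omega_z|\le h^n/4$. If $z,\bar z$ are good vertices of the same lattice cube $q$, then $v_z=v_{\bar z}$ on half of $q\times h\Sigma$. By \eqref{eq: affine},
\begin{equation}\label{eq: neighbors}
|R_z-R_{\bar z}|^2+h^{-2}\sup_{x'\in q}|(a_z-a_{\bar z})(x',0)|^2\le Ch^{-n}(\eps_z+\eps_{\bar z}).
\end{equation}

The next result says that a crack smaller than the cross-section cannot act as a hinge. In case (L) it is a version of the truss argument of \cite{GG}.

\begin{prop}\label{prop: bridge}
Let $D\subset\R^{n-1}$ be a bounded connected Lipschitz domain with $|D|=1$. Let $N\ge2$, $U:=(0,N)\times D$ and $\eta\in(0,1)$. Let $w_i\in X(U)$ satisfy $\int_Ud^2(\nabla w_i)\,dx\to0$ and $\Hm^{n-1}(J_{w_i})\le1-\eta$. Suppose that $a_i,b_i$ are rigid motions, that $E_i\subset(0,1)\times D$ and $E_i'\subset(N-1,N)\times D$ have measure at least $1-\eta/8$, and that
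\[
\sup_{E_i}|w_i-a_i|+\sup_{E_i'}|w_i-b_i|\to0.
\]
Then $|a_i-b_i|\to0$.
\end{prop}

\begin{proof}
\emph{Case (L).} Let $\xi=e_1+(0,\zeta)$ and consider the segments $\{(0,z)+s\xi:0<s<N\}$ with $z\in D$. Take $|\zeta|$ so small that $|\xi|\le1+\eta/8$ and that the segments lie in $U$ for a set of $z$ of measure at least $1-\eta/8$. From this set we discard those $z$ whose segment
\begin{itemize}
\item meets $J_{w_i}$ (measure at most $|\xi|(1-\eta)\le1-7\eta/8$);
\item meets $E_i$ or $E_i'$ in a set of length zero (measure at most $\eta/4$);
\item satisfies $\int_0^N|ew_i|\,ds>8\eta^{-1}\|ew_i\|_{L^1}$ (measure at most $\eta/8$).
\end{itemize}
A set of measure at least $3\eta/8$ remains. On almost every remaining segment, $w_i\cdot\xi$ is absolutely continuous with derivative $ew_i\,\xi\cdot\xi$ \cite{DM}, while $a_i\cdot\xi$ and $b_i\cdot\xi$ are constant. So $\xi\cdot(a_i-b_i)(0,z)\to0$ uniformly for these $z$. By \eqref{eq: affine}, the affine function $\xi\cdot(a_i-b_i)(0,\cdot)$ tends to zero. Using $n$ independent directions $\xi$ we get $(a_i-b_i)(0,\cdot)\to0$. Skew-symmetry then gives $|a_i-b_i|\to0$.

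\emph{Case (N).} Composing with $a_i^{-1}$, we may assume $a_i=\id$. It suffices to prove the claim along a subsequence. The gradients $\nabla w_i$ are bounded in $L^2$. By the coarea formula, for a large $\Lambda>2\sup_U|x|$ there are $t_i\in(\Lambda,2\Lambda)$ with
\[
\Hm^{n-1}(U\cap\partial^*\{|w_i|<t_i\}\setminus J_{w_i})\le\eta/8.
\]
Let $\tilde w_i:=w_i$ on $\{|w_i|<t_i\}$ and $\tilde w_i(x):=x+3\Lambda e_1$ elsewhere. By Ambrosio's compactness theorem \cite[Theorems 4.7, 4.8]{AFP}, a subsequence converges in $L^2$ to some $w\in\SBV^2(U;\R^n)$ with $\Hm^{n-1}(J_w)\le1-7\eta/8$.

Let $g$ be the quasiconvex envelope of $d^2$. Applying \eqref{eq: FJM} to maps with affine boundary values shows $g\ge c\,d^2$. Quasiconvex integrals with quadratic growth and coercivity are lower semicontinuous along $\SBV$ sequences with bounded jump sets \cite[Theorem 5.29]{AFP}. Using this for $g+\kappa|\cdot|^2$ and letting $\kappa\to0$, we find $\nabla w\in SO(n)$ almost everywhere. By \cite[Theorem 1.1]{CGP}, $w$ is therefore a rigid motion on each piece of a Caccioppoli partition.

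Two distinct rigid motions agree at most on an affine subspace of dimension $n-2$. Hence the set $Z:=\{w=\id\}$ has perimeter at most $\Hm^{n-1}(J_w)$ in $U$. Also $|Z\cap((0,1)\times D)|\ge1-\eta/8$, since $\tilde w_i=w_i$ on $E_i$ for large $i$. Slicing in the direction $e_1$ gives
\[
|Z\cap((N-1,N)\times D)|\ge(1-\eta/8)-(1-7\eta/8)=3\eta/4.
\]
So for large $i$ there are subsets of $E_i'$ of measure at least $\eta/2$ on which $\tilde w_i-\id\to0$ uniformly. On these sets $\tilde w_i=w_i$, and thus $b_i-\id\to0$ uniformly there. Now \eqref{eq: affine} gives $b_i\to\id$.
\end{proof}

\section{Proof of compactness}\label{sec: compactness}

In this section we use the energy only through the bound
\begin{equation}\label{eq: bound}
\sup_h\Big(h^{-k-2}\int_{\Omega_h}d^2(\nabla w_h)\,dx+h^{-k}\Hm^{n-1}(J_{w_h})\Big)<\infty,
\end{equation}
and the barycenter of $\Sigma$ plays no role. We first decompose $y_h$ outside a small set.

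\begin{prop}\label{prop: decomposition}
Let $w_h\in X(\Omega_h)$ satisfy \eqref{eq: bound}. Then there are $(u_h,R_h)\in\SBV^2(S;\R^n\times\R^{n\times n})\cap L^\infty$, fields $\bar R_h:S\to\calG$, maps $\alpha_h\in H^1(\Omega_1;\R^n)$ and sets $\tau_h\subset\Omega_1$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $|\tau_h|\le Ch$ and $\int_{\Omega_1\cap\partial^*\tau_h}|(\nu',\frac1h\nu'')|\,d\Hm^{n-1}\le C$.
\item $R_h$ takes values in the convex hull of $\calG$, and
\[
\Hm^{m-1}(J_{u_h}\cup J_{R_h})+\|\nabla R_h\|_{L^2}\le C,\qquad\|\nabla u_h-(R_h)_\parallel\|_{L^2}+\|R_h-\bar R_h\|_{L^2}\le Ch.
\]
\item $\|\alpha_h\|_{L^2}+\|\nabla''\alpha_h\|_{L^2}+h\|\nabla'\alpha_h\|_{L^2}\le C$.
\item On $\Omega_1\setminus\tau_h$ we have $y_h=u_h+hR_h\tilde x+h^2\alpha_h$ and $\nabla_hy_h=\bar R_h+hH_h$. Here
\[
H_h:=N_h(x')+(\partial_1R_h\tilde x|\cdots|\partial_mR_h\tilde x\,|\,\nabla''\alpha_h)+(h\nabla'\alpha_h|0),
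\]
with $N_h$ bounded in $L^2(S)$. In particular, $H_h$ is bounded in $L^2(\Omega_1)$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix any sufficiently small $\delta$. Let $S_h$ be the union of the closed cubes of the lattice $h\Z^m$ all of whose vertices are $\delta$-good. The cells $Q_z$ have bounded overlap and $\partial S$ is Lipschitz. So by \eqref{eq: bound}, at most $Ch^{1-m}$ other lattice cubes meet $S$. Consequently
\[
|S\setminus S_h|\le Ch,\qquad\Hm^{m-1}(\partial S_h)\le C,\qquad\sum_z\eps_z\le Ch^{k+2},
\]
where sums run over good $z$.

Let $\varphi_z(x')$ be the multilinear hat functions of the lattice. On $S_h$ define
\[
(u_h,R_h):=\sum_z\varphi_z\hat a_z,
\]
and on each cube let $\bar R_h:=R_z$ for one of its vertices $z$. On $S\setminus S_h$ let $(u_h,R_h):=\hat a$ and $\bar R_h:=\nabla a$ for a fixed rigid motion $a$. On a cube of $S_h$ with vertex $\bar z$,
\[
\nabla R_h=\sum_z(R_z-R_{\bar z})\otimes\nabla\varphi_z,\qquad\nabla u_h-(R_h)_\parallel=\sum_z(a_z-a_{\bar z})(x',0)\otimes\nabla\varphi_z.
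\]
By \eqref{eq: neighbors} we obtain
\[
h^2\|\nabla R_h\|_{L^2}^2+\|\nabla u_h-(R_h)_\parallel\|_{L^2}^2+\|R_h-\bar R_h\|_{L^2}^2\le Ch^{m-n}\sum_z\eps_z\le Ch^2.
\]
This is (ii), since jumps occur only on $\partial S_h$.

Next let $\psi_h:=\sum_z\varphi_z(v_z-a_z)\in H^1(\Omega_h;\R^n)$ and $\alpha_h:=h^{-2}\psi_h\circ T_h$. By \eqref{eq: cell}, $h^{-2}\|\psi_h\|_{L^2}^2+\|\nabla\psi_h\|_{L^2}^2\le Ch^{k+2}$, which rescales to (iii). Finally put
\[
\tau_h:=((S\setminus S_h)\times\Sigma)\cup\bigcup_zT_h^{-1}(\omega_z).
\]
Then (i) follows from \eqref{eq: cell} and \eqref{eq: bound}. Outside $T_h(\tau_h)$ we have $w_h=\sum_z\varphi_zv_z=\sum_z\varphi_za_z+\psi_h$, which is the first identity in (iv). The second follows from the locality of the approximate gradient, with $hN_h:=R_h-\bar R_h+(\nabla u_h-(R_h)_\parallel|0)$.
\end{proof}

The jump set of $(u_h,R_h)$ is too large by a constant factor. We will recover the sharp constant from the following statement about rods.

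\begin{lemma}\label{lemma: rod}
Let $m=1$, and let $w_h$ satisfy \eqref{eq: bound} and $\Hm^{n-1}(J_{w_h})\le(1-\eta)h^{n-1}$ for some $\eta\in(0,1)$. Then along a subsequence $y_h\to(y,R,\{S\})$ with $y$ and $R$ in $H^1(S)$.
\end{lemma}

\begin{proof}
Carry out the preceding construction with $\delta$ so small that $|\omega_z|\le\eta h^n/16$. The set $S_h$ is a union of intervals, separated by boundedly many gaps of length at most $Ch$. Along a subsequence, the number of gaps and their lengths in units of $h$ are constant.

Let $(z,\bar z)$ be a gap, so that $z$ and $\bar z$ are good. Rescale $w_h$, $a_z$ and $a_{\bar z}$ on $(z-h,\bar z+h)\times h\Sigma$ by the factor $1/h$ in both domain and range. The integral of $d^2$ becomes at most $Ch^{-n}h^{n+1}\to0$. By \eqref{eq: cell} and Chebyshev's inequality, Proposition \ref{prop: bridge} applies. It gives
\[
|R_z-R_{\bar z}|+|(a_z-a_{\bar z})(z,0)|\to0.
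\]

Subtract a neutral motion from $w_h$ so that $(u_h,R_h)$ is bounded at the left endpoint of $S_h$. The derivative of $R_h$ is bounded in $L^2(S_h)$, and its increments across the gaps tend to zero. Thus $R_h$ is bounded on $S_h$. It follows that the derivative of $u_h$ is bounded in $L^2(S_h)$, and that its increments across the gaps tend to zero as well. So $(u_h,R_h)$ differs on $S_h$ by a uniformly vanishing amount from a bounded sequence in $H^1(S)$. The claim follows from Proposition \ref{prop: decomposition}(i), (iv).
\end{proof}

\begin{lemma}\label{lemma: unique}
Suppose that $y_h\to(y,R,\calP)$ and $y_h\to(y^*,R^*,\calP^*)$. Then $\calP=\calP^*$ up to null sets and labels. On each piece, $(y,R)-(y^*,R^*)=\hat c$ for some neutral motion $c$.
\end{lemma}

\begin{proof}
If $|P_j\cap P_i^*|>0$, then $c_h:=a_h^{*i}-a_h^j$ has the property that $(c_h\circ T_h,\nabla c_h)$ converges in measure on $(P_j\cap P_i^*)\times\Sigma$. So $\nabla c_h$ converges, and then so does $c_h(0)$. As the motions of different pieces diverge from each other, $i$ and $j$ determine one another.
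\end{proof}

We also need the piecewise Poincar\'e inequality; see \cite{Fr18}.

\begin{lemma}\label{lemma: Poincare}
For $u\in\GSBV^2(S)$ there is a function $\bar u$ with $|u-\bar u|\le2$ which is constant on the pieces of a Caccioppoli partition of total perimeter in $S$ at most $C(\|\nabla u\|_{L^1}+\Hm^{m-1}(J_u))$.
\end{lemma}

\begin{proof}
For $l\in\Z$, the coarea formula gives $t_l\in(l,l+1)$ with
\[
\Hm^{m-1}(S\cap\partial^*\{u>t_l\}\setminus J_u)\le\int_{\{l<u<l+1\}}|\nabla u|\,dx'.
\]
Put $\bar u:=t_l$ on $\{t_l<u\le t_{l+1}\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: compactness}]
We first pass to a subsequence along which the lower limit in (iii) is a limit. Let $u_h,R_h,\alpha_h,\tau_h$ be given by Proposition \ref{prop: decomposition}.

\emph{Step 1: the limit.} In case (L), Lemma \ref{lemma: Poincare} gives piecewise constant skew-symmetric fields $A_h$ with $|R_h-A_h|\le C$. In case (N) this bound holds with $A_h:=0$. The functions $u_h-A_h(x',0)^T$ then have gradients bounded in $L^2$ and jump sets of bounded measure, so the lemma applies to them too. On the common refinement we obtain Caccioppoli partitions $(P_h^l)_l$ of bounded total perimeter and neutral motions $c_h^l$ such that
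\[
(\tilde u_h,\tilde R_h):=(u_h,R_h)-\sum_l\1_{P_h^l}\,\hat c_h^{\,l}
\]
is bounded in $L^\infty$. Note that $\nabla\tilde R_h=\nabla R_h$ and $\nabla\tilde u_h-(\tilde R_h)_\parallel=\nabla u_h-(R_h)_\parallel$. By Ambrosio's theorem and Proposition \ref{prop: decomposition}(ii), a subsequence satisfies
\begin{equation}\label{eq: limit R}
(\tilde u_h,\tilde R_h)\to(\tilde y,\tilde R)\in\calA_b\ \text{ in }L^2,\qquad\nabla R_h\rightharpoonup\nabla\tilde R\ \text{ in }L^2.
\end{equation}
Order the pieces by decreasing volume. By \cite[Theorem 4.19, Remark 4.20]{AFP} we may assume that $P_h^l\to P^l$ in measure, where $(P^l)$ is a Caccioppoli partition. We discard the indices with $|P^l|=0$.

We now merge pieces, as in the compactness theorem of Chambolle and Crismale \cite{CC} on a fixed domain. After a diagonal argument, each difference $c_h^l-c_h^{l'}$ either converges or tends to infinity in norm. Call $l$ and $l'$ equivalent in the first case. Let $P_j$ be the union of the $P^l$ in the $j$-th class, and let $a_h^j$ be $c_h^l$ for one fixed member $l$ of this class. For every $l$ in the class put $c^l:=\lim_h(c_h^l-a_h^j)$. Then $|a_h^i-a_h^j|\to\infty$ for $i\ne j$. With
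\[
(y,R):=(\tilde y,\tilde R)+\sum_l\1_{P^l}\,\hat c^{\,l},\qquad\calP:=(P_j),
\]
we have $(y,R,\calP)\in\calA$ and $\nabla R=\nabla\tilde R$.

\emph{Step 2: proof of (i) and (ii).} On $((P_h^l\cap P^l)\times\Sigma)\setminus\tau_h$, with $l$ in the $j$-th class,
\begin{align*}
y_h-a_h^j\circ T_h-y&=\tilde u_h-\tilde y+h\tilde R_h\tilde x+h^2\alpha_h+\big[(c_h^l-a_h^j)\circ T_h-c^l(x',0)\big],\\
\nabla_hy_h-\nabla a_h^j-R&=\tilde R_h-\tilde R+\bar R_h-R_h+hH_h+\big[\nabla(c_h^l-a_h^j-c^l)\big].
\end{align*}
The terms outside the brackets tend to zero in $L^2(\Omega_1)$. Choose $l_h\to\infty$ so slowly that the brackets tend to zero uniformly for $l\le l_h$, and that $\sum_{l\le l_h}|P^l\setminus P_h^l|\to0$. Then (i) and (ii) hold for
\[
\sigma_h:=\tau_h\cup\Big(S\setminus\bigcup_{l\le l_h}(P_h^l\cap P^l)\Big)\times\Sigma.
\]
In particular, $y_h\to(y,R,\calP)$.

\emph{Step 3: proof of (iii).} We slice the body into rods. A reduction from plates to rods, by blow-up, is also used in \cite{FKZ25}.

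Let $\calJ:=J_y\cup J_R\cup\partial^*\calP$, with normal $\nu$. Define measures on $S$ by $\lambda_h(E):=h^{-k}\Hm^{n-1}(J_{w_h}\cap(E\times h\Sigma))$. We may assume $\lambda_h\overset*\rightharpoonup\lambda$. We claim that
\begin{equation}\label{eq: box}
\int_{\calJ\cap V}|\nu\cdot\xi|\,d\Hm^{m-1}\le\lambda(\overline V)
\end{equation}
for every unit vector $\xi\in\R^m$ and every open cube $V\Subset S$ with an edge parallel to $\xi$. This suffices. Indeed, decomposing open sets into cubes with negligible boundaries gives $\lambda\ge|\nu\cdot\xi|\,\Hm^{m-1}\llcorner\calJ$. Taking the supremum over a countable dense set of $\xi$ gives $\lambda\ge\Hm^{m-1}\llcorner\calJ$, and (iii) follows.

Conjugation by an orthogonal matrix preserves $d$ and the rigid and neutral motions. So we may assume $\xi=e_1$ and $V=I\times V'$, with points $x'=(s,t)$. If $m=1$, the variable $t$ is absent. Let $j(x')$ be the index of the piece of $\calP$ containing $x'$, and put $\Phi:=(y,R,j)$. This function is the sum of an $\SBV^2$ function and a function that is affine on each $P^l$. By the slicing theory of $\BV$ and the local structure of Caccioppoli partitions \cite[Section 3.11, Theorem 4.17]{AFP}, for almost every $t$ the function $\Phi(\cdot,t)$ is piecewise $H^1$ on $I$, and it jumps exactly where $(s,t)\in\calJ$. If $\#(t)$ is the number of these jumps, the left side of \eqref{eq: box} equals $\int_{V'}\#(t)\,dt$.

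Put $D:=(0,1)^{m-1}\times\Sigma$. Let $w_h^t$ be the restriction of $w_h(\cdot+(0,t,0))$ to the rod $I\times hD$, and let $y_h^t$ be its rescaling to $I\times D$. Define
\[
f_h(t):=h^{1-n}\Hm^{n-1}(J_{w_h^t}),\qquad g_h(t):=h^{-n-1}\int_{I\times hD}d^2(\nabla w_h^t)\,dx.
\]
By Fubini's theorem, $\limsup_h\int_{V'}f_h\le\lambda(\overline V)$ and $\int_{V'}g_h\le C$.

Translations are continuous with respect to convergence in measure. Therefore $\Phi(s,t+h\zeta)\to\Phi(s,t)$ in measure as a function of $(s,t,\zeta)\in V\times(0,1)^{m-1}$. Combine this with $y_h\to(y,R,\calP)$ and Fubini's theorem. Along a subsequence, and for almost every $t$, we find that $y_h^t$ converges in the sense of Definition \ref{def: convergence} to the slice of $(y,R,\calP)$ at $t$. The neutral motions are $a_h^j(\cdot+(0,t,0))$.

Fix $\kappa>0$ and such a $t$ for which $\liminf_h(f_h+\kappa g_h)(t)$ is finite. Pass to a subsequence that attains this lower limit. Then $w_h^t$ satisfies \eqref{eq: bound} for the rod. Let $I_0\subset I$ be an open interval containing a jump of $\Phi(\cdot,t)$. Then
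\[
\liminf_hh^{1-n}\Hm^{n-1}(J_{w_h^t}\cap(I_0\times hD))\ge1.
\]
Otherwise Lemmas \ref{lemma: rod} and \ref{lemma: unique}, applied on $I_0\times hD$, would show that $\Phi(\cdot,t)$ is continuous on $I_0$. Using disjoint intervals around the jumps we obtain $\#(t)\le\liminf_h(f_h+\kappa g_h)(t)$. Fatou's lemma gives $\int_{V'}\#(t)\,dt\le\lambda(\overline V)+C\kappa$. Letting $\kappa\to0$ proves \eqref{eq: box}.
\end{proof}

\section{The lower bound}

The decomposition of Proposition \ref{prop: decomposition} identifies the limiting strain directly.

\begin{proof}[Proof of Theorem \ref{thm: Gamma}(i)]
We may assume that $E_h(y_h)$ has a finite limit. By Lemma \ref{lemma: unique}, $(y,R,\calP)$ differs from the limit constructed in Section \ref{sec: compactness} only by a neutral motion on each piece of $\calP$. So it lies in $\calA$ and has the same energy, and we may assume that the two coincide. Theorem \ref{thm: compactness}(iii) then gives the bound on the surface term.

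For the bulk term, pass to a subsequence such that $N_h\rightharpoonup N$ in $L^2(S)$ and $\alpha_h\rightharpoonup\alpha$ in $L^2(S;H^1(\Sigma;\R^n))$. The sequence $h\nabla'\alpha_h$ is bounded in $L^2$ and $h\alpha_h\to0$, so $h\nabla'\alpha_h\rightharpoonup0$. Together with \eqref{eq: limit R} this shows
\[
H_h\rightharpoonup N(x')+(\partial_1R\tilde x|\cdots|\partial_mR\tilde x\,|\,\nabla''\alpha)\quad\text{in }L^2(\Omega_1).
\]
Let $\chi_h$ be the characteristic function of $\{|H_h|\le h^{-1/2}\}\setminus\tau_h$, so that $\chi_h\to1$ in measure. Put $G_h:=\chi_hH_h$ in case (L), and $G_h:=\chi_h\bar R_h^TH_h$ in case (N). In case (N), $\bar R_h\to R$ boundedly in measure. In both cases, after renaming $N$ and $\alpha$,
\[
G_h\rightharpoonup G=N(x')+(K\tilde x\,|\,\nabla''\alpha).
\]
The invariance of $W$, and a Taylor expansion in case (N), give
\[
h^{-2}W(\nabla_hy_h)\ge\tfrac12\calQ(G_h)-o(1)|G_h|^2
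\]
uniformly on $\Omega_1$. Since $\calQ$ is convex, the lower limit of the bulk term is at least $\frac12\int_{\Omega_1}\calQ(G)\,dx$.

Fix $x'$ and let $\bar G:=\int_\Sigma G\,dx''$. As $\Sigma$ has barycenter zero, $G-\bar G=(K\tilde x\,|\,\nabla''\mathring\alpha)$, where $\mathring\alpha:=\alpha-(\int_\Sigma\nabla''\alpha)\,x''$. Therefore
\[
\int_\Sigma\calQ(G)\,dx''=\calQ(\bar G)+\int_\Sigma\calQ(G-\bar G)\,dx''\ge\calQ_\Sigma(K).
\]
Integration over $S$ completes the proof.
\end{proof}

\section{The upper bound}

In case (N) the strain of the recovery sequence must be uniformly small, because $W$ may be infinite away from $SO(n)$. We achieve this by truncating only the frame, and cutting out the region where the truncation changes it too much.

\begin{proof}[Proof of Theorem \ref{thm: Gamma}(ii)]
Put $\calJ:=J_y\cup J_R\cup\partial^*\calP$ and $a_h:=\sum_j\1_{P_j}(j-1)e_1/h$, and fix $\eta>0$. The function $\calQ_\Sigma$ is a quadratic form. Approximating $K$ by simple functions, and using the density of smooth functions in $L^2(S;H^1(\Sigma))$, we find $\alpha\in C^\infty(\overline{\Omega_1};\R^n)$ such that $G:=(K\tilde x\,|\,\nabla''\alpha)$ satisfies
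\[
\int_{\Omega_1}\calQ(G)\,dx\le\int_S\calQ_\Sigma(K)\,dx'+\eta.
\]
We construct $y_h$ with $\limsup_hE_h(y_h)\le E_0(y,R,\calP)+C\eta$, such that $(y_h-a_h,\nabla_hy_h)\to(y,R)$ in measure outside a set of measure at most $\eta$. A diagonal argument and part (i) then give the claim.

\emph{Case (L).} Let $y_h:=a_h+y+hR\tilde x+h^2\alpha$. By the definition of $\calA$, $w_h$ is the sum of a bounded $\SBV^2$ function and a piecewise rigid motion on a Caccioppoli partition. So $w_h\in\GSBD^2(\Omega_h)$, and $J_{w_h}\subset\calJ\times h\Sigma$ up to a null set. Moreover $\nabla_hy_h=R+hG+h^2(\nabla'\alpha|0)$ with $R$ skew-symmetric. This gives the desired bound.

\emph{Case (N).} Apply Lemma \ref{lemma: Lusin} to $R$. We obtain a set $\omega$ and approximations $R^\lambda$. Choose $\lambda_h\to\infty$ such that $h\lambda_h\to0$, but so slowly that
\[
|D_h|=o(h^2),\qquad\text{where }R_h:=R^{\lambda_h},\quad D_h:=\{R_h\ne R\}\setminus\omega.
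\]
This is possible by the last assertion of that lemma, which also gives $\int_{D_h}|\nabla R_h|^2+|\nabla R|^2\,dx'\to0$. Hence $\theta_h:=\1_{S\setminus\omega}|R_h-R|$ satisfies
\[
\int_S|\nabla\theta_h|\,dx'\le|D_h|^{1/2}\,o(1)=o(h).
\]
By the coarea formula there are $t_h\in(h,2h)$ with $\Hm^{m-1}(S\cap\partial^*\{\theta_h>t_h\}\setminus J_{\theta_h})\to0$. Let $\omega_h:=\omega\cup\{\theta_h>t_h\}$, which is contained in $\omega\cup D_h$. Define
\[
y_h:=\begin{cases}a_h+y+hR_h\tilde x+h^2R_h\alpha&\text{on }(S\setminus\omega_h)\times\Sigma,\\ T_h&\text{on }\omega_h\times\Sigma.\end{cases}
\]
Then $w_h\in\GSBV^2(\Omega_h;\R^n)$. Since $J_{\theta_h}\subset J_R\cup J_{R_h}\cup\partial^*\omega$ up to a null set,
\[
h^{-k}\Hm^{n-1}(J_{w_h})\le\Hm^{m-1}(\calJ)+2\eta+o(1).
\]
On $\omega_h\times\Sigma$ the elastic energy vanishes. Elsewhere $\nabla_hy_h=R(\Id+hG_h)$, where the columns of $RG_h$ are
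\[
\partial_iR_h\tilde x+h\,\partial_i(R_h\alpha)\quad(i\le m),\qquad h^{-1}(R_h-R)e_i+R_h\partial_i\alpha\quad(i>m).
\]
There we have $|R_h-R|\le2h$, and so $|G_h|\le C(1+\lambda_h)$. Thus $hG_h\to0$ uniformly, and the integral of $|G_h|^2$ over $(D_h\setminus\omega_h)\times\Sigma$ tends to zero. Outside $\omega\cup D_h$ we have $|G_h-G|\le Ch(1+|\nabla R|)$ almost everywhere. Hence $\1_{S\setminus\omega_h}G_h\to\1_{S\setminus\omega}G$ in $L^2(\Omega_1)$. A Taylor expansion gives
\[
\limsup_{h\to0}h^{-2}\int_{\Omega_1}W(\nabla_hy_h)\,dx\le\frac12\int_{\Omega_1}\calQ(G)\,dx.
\]
The required convergence holds on $(S\setminus\omega)\times\Sigma$, and $d(\nabla_hy_h)\to0$ uniformly on $\Omega_1$.
\end{proof}

\section{Discussion}

Theorem \ref{thm: rigidity} is informative only when the jump set is small. We have not proved a quantitative piecewise estimate for large jump sets, such as the planar one in \cite{FS}. The dimension reduction does not need it. Cells with a large jump set are few enough to be discarded, and the sharp surface constant comes from the qualitative Proposition \ref{prop: bridge}.

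In case (L) we have kept the scaling of \cite{GG}, in which all components of the displacement are measured on the same scale. We therefore do not follow the in-plane displacement of order $h$, which produces an additional membrane term in \cite{BH,AT}. On the other hand, we describe the limit on the whole body, including the pieces that escape to infinity, and we retain the frame $R$, which carries the torsion of a rod.

In case (N) we have treated only the bending regime, and we have not imposed global injectivity. The von K\'arm\'an regimes with fracture are not addressed here. Theorem \ref{thm: rigidity} holds at every energy scale, so it is available for those problems and for the linearization of the Griffith energy in three dimensions.

\appendix
\section{Lipschitz approximation in $\SBV^2$}

\begin{lemma}\label{lemma: Lusin}
Let $u\in\SBV^2(S;\R^N)\cap L^\infty$ and $\eta>0$. There are a set $\omega\subset S$ with $|\omega|+\Hm^{m-1}(\partial^*\omega)\le\eta$ and, for large $\lambda$, functions $u^\lambda\in\SBV^2(S;\R^N)$ such that
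\[
|u^\lambda|+|\nabla u^\lambda|\le\lambda\ \text{ a.e.},\qquad\Hm^{m-1}(J_{u^\lambda}\setminus J_u)\le\eta,\qquad\lim_{\lambda\to\infty}\lambda^2|\{u^\lambda\ne u\}\setminus\omega|=0.
\]
\end{lemma}

\begin{proof}
A function $v\in H^1(V)$ on a bounded Lipschitz domain has Lipschitz truncations $v^\lambda$ with $\|v^\lambda\|_{W^{1,\infty}}\le C\lambda$ and $\lambda^2|\{v^\lambda\ne v\}|\to0$; see \cite[Proposition A.1]{FJM}. For $m=1$ we apply this between consecutive jumps and take $\omega=\emptyset$. Now let $m\ge2$.

Since $J_u$ is rectifiable, a standard covering argument gives finitely many disjoint open cubes $q_i\Subset S$ and Lipschitz graphs $\Gamma_i\subset q_i$ such that
\[
\Hm^{m-1}\Big(J_u\,\triangle\,\bigcup_i\Gamma_i\Big)\le\eta.
\]
Here $\Gamma_i$ passes through the center of $q_i$ and is a graph of slope at most $1/(4m)$ over a face. It splits $q_i$ into two domains $q_i^\pm$, which are uniformly bi-Lipschitz equivalent to half-cubes of the same size. Choose $\varphi_i\in C_c^\infty(q_i;[0,1])$ equal to one on such large sets that, with $\varphi_0:=1-\sum_{i\ge1}\varphi_i$, we have $\Hm^{m-1}(J_{\varphi_0u})\le2\eta$.

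For a scalar $\SBV^2$ function $g$, Proposition \ref{prop: Korn} applied to $ge_1$ in dimension $m$ gives an $H^1$ function equal to $g$ outside a set of perimeter at most $C\Hm^{m-1}(J_g)$. By a change of variables and scaling, the constant is the same for all $q_i^\pm$. Apply this to the components of $\varphi_0u$ on $S$, and to those of $u$ on each $q_i^\pm$. We obtain Sobolev functions $v_0$ and $v_{i,\pm}$. The union $\omega$ of the exceptional sets has perimeter at most $C\eta$, with $C$ independent of $\eta$. The isoperimetric inequality bounds its volume. Put
\[
u^\lambda:=v_0^\lambda+\sum_{i,\pm}\1_{q_i^\pm}\,\varphi_i\,v_{i,\pm}^\lambda.
\]
This function jumps only on $\bigcup_i\Gamma_i$. It equals $u$ outside $\omega$ and a set of measure $o(\lambda^{-2})$, and it satisfies $|u^\lambda|+|\nabla u^\lambda|\le C(\eta)\lambda$. Rescaling $\eta$ and $\lambda$ by constant factors gives the claim.
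\end{proof}

\end{document}
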